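\documentclass[11pt]{amsart}
\usepackage[text={400pt,640pt},centering]{geometry}
\usepackage{amssymb,mathtools,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}[1]{\left\lfloor \tfrac12 |#1| \right\rfloor}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Susceptibility of the two-dimensional $\pm J$ spin glass]{Infinite susceptibility of the two-dimensional $\pm J$ spin glass at zero temperature}
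\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spin-glass susceptibility of the Edwards--Anderson model on the square lattice, with independent fair $\pm1$ couplings, diverges at zero temperature. In particular, the ground-state correlations do not decay exponentially, although the ground-state entropy is extensive. The proof uses the dual of the linear program satisfied by ground states, whose solutions are height functions on the faces of the lattice. If the susceptibility were finite, these height functions would be flat and would select one of the two sublattices of faces. We show that this selection would be independent of the couplings and would affect local excitation energies, and we rule this out by an Aizenman--Wehr argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $(J_e)$ be independent random variables, uniformly distributed on $\{-1,1\}$ and indexed by the edges of the square lattice. For $L\ge4$, we set $\Lambda_L:=\{1,\dots,L\}^2$, and we consider the Edwards--Anderson Hamiltonian \cite{EA}
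\begin{equation*}
H_L(\sigma):=-\sum_{e=\{x,y\}}J_e\sigma_x\sigma_y,\qquad \sigma\in\{-1,1\}^{\Lambda_L}.
\end{equation*}
We allow for two boundary conditions. In the \emph{periodic} case, $L$ is even and the sum runs over the edges of the torus. In the \emph{plus} case, it runs over the edges of $\Z^2$ that meet $\Lambda_L$, and the spins outside $\Lambda_L$ equal $1$. We write $\langle\cdot\rangle_{L,\beta}$ for the Gibbs average at inverse temperature $\beta\in[0,\infty]$, so that $\langle\cdot\rangle_{L,\infty}$ is the uniform average over the minimizers of $H_L$. The spin-glass susceptibility is
\begin{equation*}
\chi_L(\beta):=\frac1{L^2}\sum_{x,y\in\Lambda_L}\E\left[\langle\sigma_x\sigma_y\rangle_{L,\beta}^2\right].
\end{equation*}
At zero temperature, it is the sum over $x\in\Z^2$ of the correlation function
\begin{equation*}
G_L(x):=\frac1{L^2}\sum_{y\in\Lambda_L\cap(\Lambda_L-x)}\E\left[\langle\sigma_y\sigma_{y+x}\rangle_{L,\infty}^2\right].
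\end{equation*}

For couplings with a continuous law, the ground state is unique up to a global flip, and every squared correlation equals $1$. For $\pm1$ couplings, the number of ground states is exponential in the volume, and it is not clear that any long-range correlation survives. That it does has been a basic prediction of the physics literature since the work of Morgenstern and Binder \cite{MB} in 1980. We prove this prediction.

\begin{theorem}[Infinite susceptibility at zero temperature]\label{t.main}
For both boundary conditions, every subsequential pointwise limit $G$ of $(G_L)$ satisfies
\begin{equation*}
\sum_{x\in\Z^2}G(x)=+\infty.
\end{equation*}
In particular, $\chi_L(\infty)$ tends to infinity with $L$.
\end{theorem}

The second assertion follows from the first by Fatou's lemma. Since $\chi_L(\beta)$ converges to $\chi_L(\infty)$ for each fixed $L$, we also obtain the following.

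\begin{corollary}[Divergence at low temperature]
We have
\begin{equation*}
\lim_{\beta\to\infty}\sup_L\chi_L(\beta)=+\infty.
\end{equation*}
In particular, the squared correlations admit no exponentially decaying bound that is uniform in $L$ and $\beta$.
\end{corollary}

The proof of Theorem~\ref{t.main} is by contradiction. In Section~\ref{s.duality}, we study the ground-state energy as a function of the position of one additional frustrated face. We call this function a landscape. It changes by $\pm1$ across each edge, and its level lines solve the dual of the linear program for ground states. Spins along a level line are strongly correlated. If $G$ is summable, the level lines are therefore small, and the landscape has a well-defined level at infinity (Section~\ref{s.flat}). All faces at this level have the same color in the checkerboard coloring of the faces. This color is a random sign $\pi$, which a unit translation reverses.

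It remains to show that this symmetry cannot be broken. The difficulty is that the dual solution could depend in a complicated way on remote couplings. In Section~\ref{s.additivity}, we show that the energies of distant defects add up. It follows that $\pi$ is independent of the couplings, and that the landscape, measured from its level at infinity, has mean zero. In Section~\ref{s.uniqueness}, we deduce that the landscape is determined by the couplings and by $\pi$. The two values of $\pi$ then describe two coexisting phases with different excitation energies, and Section~\ref{s.AW} shows that this is impossible in two dimensions.

The divergence is not a general feature of frustrated planar models. Among periodic arrangements of $\pm1$ couplings on the square lattice, the fully frustrated one has algebraic correlations at zero temperature \cite{Forgacs}. The chessboard model, in which exactly the faces of one color are frustrated, has a finite correlation length \cite{WZ}. In the latter model, the couplings themselves break the symmetry between the two colors.

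Much more than Theorem~\ref{t.main} is predicted. Many numerical studies found that $G(x)\approx|x|^{-\eta}$, with estimates such as $\eta\approx0.14$ \cite{KL,PB} or $\eta\approx0.22$ \cite{Hartmann}. Other works argue that $G$ has a positive limit at infinity \cite{JLMM,THM}. Our result does not decide between these two pictures. Nor does it cover free boundary conditions or odd tori, whose dual graphs are not bipartite, or the regime in which $L$ tends to infinity before $\beta$ does.

The rigorous theory of ground states has mostly dealt with continuous couplings; see for instance \cite{ADNS,Chatterjee,NS01,NS26}. For $\pm1$ couplings, the degeneracy of ground states was studied in \cite{ARS}, but we know of no earlier result excluding exponential decay of $G$.

Several of our tools are classical. The reduction of planar ground states to a matching problem is from \cite{BMRU80}, and it was used in \cite{BMRU82} to compute the bonds on which all ground states agree. The relevant duality is due to Edmonds and Johnson \cite{EJ} and to Seymour \cite{Seymour}; we use the canonical dual solution found by Seb\H{o} \cite{Sebo}. Our arguments on unions of odd sets are variants of the uncrossing of tight cuts in matching theory \cite{LP}. The infinite-volume object of Section~\ref{s.duality} is a metastate that records local excitations, as in \cite{AW,NS01}, and Section~\ref{s.AW} adapts the argument of Aizenman and Wehr \cite{AW}. The alternative between slow decay of correlations and a broken sublattice symmetry goes back to Lieb, Schultz and Mattis \cite{LSM}; versions for loop models and height functions appear in \cite{AN,CPST}. For disordered quantum magnets, it was combined heuristically with an Imry--Ma argument in \cite{KNS}.

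\section{Ground states and their dual description}\label{s.duality}

From now on, we assume that $G_L$ converges along a subsequence to a function $G$ such that
\begin{equation}\label{e.hyp}
\sum_{x\in\Z^2}G(x)<+\infty.
\end{equation}
In this section, we construct an infinite-volume limit along a further subsequence and describe its dual solutions.

\subsection{Joins}

Two faces of $\Z^2$ are adjacent if they share an edge, and a \emph{ray} is an infinite self-avoiding path of adjacent faces. We fix a face $o$. Distances $|x-y|$ and diameters are measured in the supremum norm. We write symmetric differences as products, and identify a point with the corresponding singleton. Thus $SS'=S\mathbin{\triangle}S'$ and $Suv=S\mathbin{\triangle}\{u\}\mathbin{\triangle}\{v\}$. An \emph{even} or \emph{odd} set is a finite set whose cardinality has this parity.

For a set of edges $F$, let $\partial F$ be the set of faces that have an odd number of edges in $F$. We say that $F$ is an \emph{$R$-join} if $\partial F=R$. For an even set $S$, let $d(S)$ be the least cardinality of a finite $S$-join. For a set of faces $U$, the \emph{cut} $\delta U$ is the set of edges that separate a face of $U$ from a face outside $U$. If $U$ is finite, then
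\begin{equation}\label{e.parity}
|F\cap\delta U|\equiv|\partial F\cap U|\pmod 2.
\end{equation}

Let $\sG_L$ be the dual graph of the finite system. It is the $L\times L$ torus in the periodic case and the $(L+1)\times(L+1)$ grid in the plus case, so it is connected and bipartite. Let $T:=\partial\{e:J_e=-1\}$ be the set of frustrated faces, and let $\nu(R)$ be the least cardinality of an $R$-join in $\sG_L$. For an even set $S$, we define
\begin{equation*}
\cE_L(S):=\nu(TS)-\nu(T),
\end{equation*}
and we let $\mu_{L,S}$ be the uniform measure on the minimum $TS$-joins.

The edges left unsatisfied by a spin configuration form a $T$-join $F$. In the plus case, this is a bijection between configurations and $T$-joins, so $\mu_{L,\varnothing}$ describes the ground states. In the periodic case, the $T$-joins fall into four homology classes, and pairs $\pm\sigma$ correspond bijectively to the joins in the class of $\{e:J_e=-1\}$. Given $T$, this class is uniformly distributed, and $\mu_{L,\varnothing}$ is a convex combination of the four ground-state measures. If $\gamma$ is a lattice path from $x$ to $y$, then $(-1)^{|F\cap\gamma|}=\sigma_x\sigma_y\prod_{e\in\gamma}J_e$. In both cases, we therefore have
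\begin{equation}\label{e.four}
\E\left[\left(\int(-1)^{|F\cap\gamma|}\,\mathrm d\mu_{L,\varnothing}(F)\right)^2\right]\le4\,\E\left[\langle\sigma_x\sigma_y\rangle_{L,\infty}^2\right].
\end{equation}

\subsection{The infinite-volume limit}

We recenter the system at a uniformly chosen point of $\Lambda_L$. The variables $\cE_L(S)$ are bounded by $d(S)$. Along a subsequence, the recentered couplings, energies and measures thus converge jointly in law to a limit
\begin{equation*}
\omega=\big(J,\ (\cE(S))_{S\text{ even}},\ (\mu_S)_{S\text{ even}}\big).
\end{equation*}
Here $J$ is a family of independent fair signs, and $\mu_S$ is a probability measure on $TS$-joins of the plane. The set $T$ contains each face independently with probability $1/2$. Since $\sG_L$ is bipartite,
\begin{equation}\label{e.lip}
|\cE(S)-\cE(S')|\le d(SS'),\qquad \cE(S)-\cE(S')\equiv d(SS')\pmod2.
\end{equation}
The law of $\omega$ is invariant under translations. For a finite set of edges $K$, let $J^K$ be obtained by reversing the couplings in $K$. The law of $\omega$ is also invariant under the \emph{flip}
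\begin{equation}\label{e.flip}
\omega\mapsto\big(J^K,\ (\cE(S\,\partial K)-\cE(\partial K))_S,\ (\mu_{S\,\partial K})_S\big),
\end{equation}
because this is the effect of replacing $J$ by $J^K$ in finite volume.

If $\mu$ is a probability measure on the $R$-joins, for some set $R$, we define
\begin{equation*}
C_\mu(x,y):=\left|\int(-1)^{|F\cap\gamma|}\,\mathrm d\mu(F)\right|,
\end{equation*}
where $\gamma$ is a path from $x$ to $y$. By \eqref{e.parity}, the choice of $\gamma$ does not matter.

\begin{definition}[Summable ensembles]
A \emph{summable ensemble} is a random measure $\mu$ of this type whose law is translation invariant and satisfies $\sum_x\E[C_\mu(0,x)^2]<+\infty$.
\end{definition}

By \eqref{e.hyp} and \eqref{e.four}, $\mu_\varnothing$ is a summable ensemble. By flip invariance, every $\mu_S$ has the same law as $\mu_\varnothing$.

\subsection{Landscapes and contours}

A \emph{height function} is an integer-valued function whose values at adjacent faces differ by exactly $1$. Each edge then has a lower and an upper face. Around a vertex of $\Z^2$, the four heights are, in cyclic order, either $(k,k+1,k+2,k+1)$ or $(k,k+1,k,k+1)$. We split the four edges at this vertex into two pairs, so that the two edges of a face of height $k$ are paired. These pairings partition the edges into closed or bi-infinite trails, which we call \emph{contours}. Each vertex lies on at most two contours. The lower faces along a contour have a common height $k$, and they belong to a single connected component of the set of faces of height at most $k$.

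A finite contour $\Gamma$ becomes a simple closed curve when its corners are rounded. We write $\Gamma^\circ$ for the set of faces that it \emph{surrounds}, so that $\Gamma=\delta\Gamma^\circ$. We set $\sgn(\Gamma):=1$ if its upper faces are inside, and $\sgn(\Gamma):=-1$ if its lower faces are inside. For a set of faces $R$, we let $[R,\Gamma]\in\{0,1\}$ be the parity of $|R\cap\Gamma^\circ|$.

For an odd set $A$, we define $\Phi_A(z):=\cE(Az)$. By \eqref{e.lip}, this is a height function. We need a slightly larger family.

\begin{definition}[Landscapes]\label{d.landscape}
Let $A$ be odd, let $u\neq v$ be faces, and set $A':=Auv$. Let $w$ be an integer with $|w|\le d(uv)$ and $w\equiv d(uv)$ modulo $2$. The \emph{landscape} with these data is the height function
\begin{equation*}
\Psi:=\min(\Phi_A,\Phi_{A'}+w).
\end{equation*}
We say that $\Psi$ \emph{certifies} $Az$ if $\Psi(z)=\Phi_A(z)$, and that it certifies $A'z$ if $\Psi(z)=\Phi_{A'}(z)+w$.
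\end{definition}

The extreme values of $w$ give $\Phi_A$ and $\Phi_{A'}-d(uv)$. In particular, $\Phi_A$ is a landscape, and it certifies $Az$ for every $z$. We use the following theorem of Seb\H{o} \cite{Sebo}; see also \cite[Section~5]{Kita}.

\begin{theorem}[\cite{Sebo}]\label{t.sebo}
Let $R$ be an odd set of vertices in a finite connected bipartite graph, and let $\psi(z)$ be the least cardinality of an $Rz$-join. Let $D$ be a connected component of $\{\psi\le k\}$, for some integer $k$. For every vertex $z$, every minimum $Rz$-join has exactly one edge in $\delta D$ if $z\notin D$, and none if $z\in D$.
\end{theorem}

The theorem is usually stated in terms of the distance from $z$ when the edges of a minimum $Rz$-join have length $-1$ and the other edges have length $1$. This distance is $\psi-\psi(z)$.

\begin{proposition}[Duality]\label{p.duality}
Almost surely, the following holds for every landscape $\Psi$ as in Definition~\ref{d.landscape}, every set $S_0$ that it certifies, and every even set $S$. The sums run over the contours of $\Psi$.
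\begin{enumerate}
\item Every $F$ in the support of $\mu_S$ satisfies $\sum_\Gamma\half{F\cap\Gamma}\le d(SS_0)$.
\item If a finite contour $\Gamma$ surrounds neither $u$ nor $v$, then $\sgn(\Gamma)=(-1)^{[TA,\Gamma]}$. For $\Psi=\Phi_A$, this holds for every finite contour.
\item If all contours are finite, then $\cE(S)-\cE(S_0)\ge\sum_\Gamma\big([TS,\Gamma]-[TS_0,\Gamma]\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first work in finite volume. We add a vertex $\star$ to $\sG_L$, and connect it to $u$ and $v$ by new paths of lengths $a,b\ge1$, with $b-a=w$. The new graph is bipartite. With $R:=TAu\cup\{\star\}$, the function $\psi$ of Theorem~\ref{t.sebo} is given on $\sG_L$ by
\begin{equation*}
\psi(z)=\min\big(a+\nu(TAz),\ b+\nu(TA'z)\big),
\end{equation*}
which is $\Psi(z)$ up to an additive constant. If $S_0\in\{Az,A'z\}$ is certified, then a minimum $TS_0$-join $F_0$ extends to a minimum $Rz$-join.

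The cuts $\delta D$ of Theorem~\ref{t.sebo} partition the edges, and each contour is contained in one of them. We partition the edges of $\sG_L$ into \emph{cells}: each closed contractible contour is a cell, and for each $D$, the remaining edges of $\sG_L$ in $\delta D$ form one cell. Every cell $\Gamma$ is a cut of $\sG_L$, so that $[TS,\Gamma]$ makes sense. By Theorem~\ref{t.sebo}, each cell contains at most one edge of $F_0$. Using \eqref{e.parity}, we get for every minimum $TS$-join $F$ that
\begin{equation*}
\cE_L(S)-\cE_L(S_0)=\sum_{\text{cells }\Gamma}\big([TS,\Gamma]-[TS_0,\Gamma]\big)+2\sum_{\text{cells }\Gamma}\half{F\cap\Gamma}.
\end{equation*}
Fix an $SS_0$-join $K$ with $d(SS_0)$ edges. Only the cells that meet $K$ contribute to the first sum. Hence the second sum is at most $d(SS_0)$.

If $\Gamma$ is a closed contractible contour and $z$ is one of its lower faces, then Theorem~\ref{t.sebo} provides a $TAz$-join or a $TA'z$-join that avoids $\Gamma$. It can be taken to be a $TAz$-join when $\Psi=\Phi_A$. In the situations of (2), we thus have $[TAz,\Gamma]=0$. This says that $[TA,\Gamma]=1$ if and only if $z\in\Gamma^\circ$, which is (2).

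By Skorokhod's theorem, we may assume that the convergence to $\omega$ is almost sure. A finite contour of the limit is then a cell for all large $L$, which gives (2) and (3). A violation of (1) would be witnessed by finitely many disjoint finite pieces of contours, and by a cylinder event of positive $\mu_S$-measure. For large $L$, this event has positive $\mu_{L,S}$-measure, and each piece lies in a single cell. Since the integer part is superadditive, this contradicts the bound on the second sum.
\end{proof}

\section{Flatness of the landscapes}\label{s.flat}

We now use summability to control the size of contours. We say that a set of edges is \emph{$j$-stiff} for $\mu$ if it shares at most $j$ edges with $\mu$-almost every $F$. Connectedness of a set of edges refers to the lattice $\Z^2$.

\begin{lemma}[Stiff sets are small]\label{l.stiff}
Let $\mu$ be a summable ensemble, and let $j\ge1$. There is $c>0$, depending only on $j$, such that every connected $j$-stiff set $\gamma$ of finite diameter $r\ge1/c$ satisfies
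\begin{equation}\label{e.stiff}
\sum_{x,y\in\gamma,\ |x-y|\ge cr}C_\mu(x,y)^2\ge cr^2.
\end{equation}
Moreover, almost surely and for every face $z$, the finite connected $j$-stiff sets whose distance to $z$ is at most their diameter have bounded diameter.
\end{lemma}

\begin{proof}
Take a self-avoiding path in $\gamma$ between two vertices at distance $r$, and set $q:=\lfloor r/(4j)\rfloor$. We cut this path at the first times at which it reaches the distances $q,2q,\dots,4jq$ from its starting point. One of the first $4j$ pieces meets $F$ with probability at most $1/4$. Hence $C_\mu(x,y)\ge1/2$ for all $x,y$ on this piece. The piece has vertices at $q+1$ consecutive distances from the starting point, and \eqref{e.stiff} follows.

The series
\begin{equation*}
\sum_{x\neq y,\ |x-z|\le2|x-y|/c}\frac{C_\mu(x,y)^2}{|x-y|^2}
\end{equation*}
has finite expectation, so it converges almost surely. By \eqref{e.stiff}, a set as in the second assertion, of diameter $r\ge1/c$, contributes at least $c$ to the terms with $|x-y|\ge cr$. This bounds $r$.
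\end{proof}

The next lemma will be used twice, each time to find a face at which a ray is free of certain contours.

\begin{lemma}[No infinite chain of odd sets]\label{l.chain}
Let $\mu$ be a summable ensemble of $R$-joins. Almost surely, there is no sequence $(V_i)_{i\ge1}$ of finite sets of faces with the following three properties.
\begin{enumerate}
\item For some $j<\infty$, we have $\sum_i\half{F\cap\delta V_i}\le j$ for $\mu$-almost every $F$.
\item Each $V_n$ and each $U_n:=V_1\cup\dots\cup V_n$ contains an odd number of points of $R$.
\item The union of the sets $V_i$ contains a ray.
\end{enumerate}
\end{lemma}

\begin{proof}
By (2), the numbers $|F\cap\delta U_n|$ and $|F\cap\delta V_n|$ are odd. Since $\delta U_n\subseteq\delta U_{n-1}\cup\delta V_n$, this gives
\begin{equation*}
|F\cap\delta U_n|\le|F\cap\delta U_{n-1}|+|F\cap\delta V_n|-1.
\end{equation*}
By (1), the cut $\delta U_n$ is therefore $(2j+1)$-stiff. For large $n$, consider the component of $U_n$ that contains the first face of the ray. Its outer boundary is a circuit in $\delta U_n$ which surrounds this face, and whose diameter tends to infinity. This contradicts Lemma~\ref{l.stiff}.
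\end{proof}

\begin{lemma}[Flatness]\label{l.flat}
Almost surely, every landscape has only finite contours, and finitely many of them surround any given face. For $\Phi_A$, the number of contours surrounding a given face is integrable.
\end{lemma}

\begin{proof}
By Proposition~\ref{p.duality}(1), the contours of a landscape that certifies $S_0$ are $1$-stiff for $\mu_{S_0}$. The first assertion thus follows from Lemma~\ref{l.stiff}.

By flip invariance, the law of the set of contours of $\Phi_A$ does not depend on $A$, and hence it is translation invariant. We may take $A=o$, so that the contours are $1$-stiff for $\mu_\varnothing$. By \eqref{e.stiff}, each of them satisfies $|\Gamma^\circ|\le C\sum_{x,y\in\Gamma}C_{\mu_\varnothing}(x,y)^2$; for small contours, the diagonal terms suffice. We sum this over the contours of diameter at most $n$ that surround some face of a fixed $n\times n$ box, take expectations, and divide by $n^2$. The expected number of contours of diameter at most $n$ around a face is thus bounded uniformly in $n$.
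\end{proof}

For a landscape $\Psi$, we can now define
\begin{equation*}
p_\Psi(z):=\sum_{\Gamma:\ z\in\Gamma^\circ}\sgn(\Gamma).
\end{equation*}
The function $\Psi-p_\Psi$ is constant. For $\Psi=\Phi_A$, we denote this constant by $h(A)$, and we write $\phi_A:=\Phi_A-h(A)$. The flip \eqref{e.flip} changes $\phi_A$ into $\phi_{A\,\partial K}$. Hence the law of $(TA,\phi_A)$ does not depend on $A$, and it is translation invariant.

For every finite set $B$, we also define
\begin{equation}\label{e.ell}
\ell_\Psi(B):=\cE(S_0)+\sum_\Gamma\big([TB,\Gamma]-[TS_0,\Gamma]\big),
\end{equation}
where $S_0$ is certified by $\Psi$. Applying Proposition~\ref{p.duality}(3) to two certified sets, in both orders, we see that the choice of $S_0$ is irrelevant. For every even $S$, we thus have
\begin{equation}\label{e.dual}
\cE(S)\ge\ell_\Psi(S),\quad\text{with equality if $\Psi$ certifies $S$.}
\end{equation}
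By Proposition~\ref{p.duality}(2), all but finitely many faces $z$ satisfy
\begin{equation}\label{e.remote}
\ell_\Psi(Az)-\ell_\Psi(A)=\ell_\Psi(A'z)-\ell_\Psi(A')=p_\Psi(z).
\end{equation}

\section{Additivity of the energies of distant defects}\label{s.additivity}

For an even set $S$ and two faces $u\neq v$, we set
\begin{equation}\label{e.s}
s_S(u,v):=h(Su)+h(Sv)-\cE(S)-\cE(Suv).
\end{equation}
With $A=Su$, this is $h(Auv)-h(A)-\phi_A(u)-\phi_A(v)$, so it measures the interaction between defects at $u$ and $v$. We will show that it vanishes with high probability when $u$ and $v$ are chosen at random in a large box, and deduce the following.

\begin{proposition}[Mean and parity of the landscape]\label{p.mean}
For every odd $A$ and every face $z$, we have $\E[\phi_A(z)]=0$. Almost surely, the sign $\pi:=(-1)^{\phi_A(o)}$ does not depend on $A$.
\end{proposition}

\subsection{A formula for the interaction}

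We first attach an integer to each landscape, by following a single ray. The interaction will turn out to be the distance between two such integers.

\begin{lemma}[Landscapes along a ray]\label{l.ray}
Almost surely, there are a ray $P$, a function $W$ on $P$, and integers $t(\Psi)$ depending only on the contours of $\Psi$, with the following property. For every finite family of landscapes, there are infinitely many $x^+\in P$ and infinitely many $x^-\in P$ such that every $\Psi$ in the family satisfies
\begin{equation}\label{e.ray}
p_\Psi(x^+)=t(\Psi)-W(x^+),\qquad p_\Psi(x^-)=W(x^-)-t(\Psi).
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1.} We construct the ray. Let $F$ be in the support of $\mu_\varnothing$. Let $z_n$ tend to infinity, let $F_n$ be in the support of $\mu_{oz_n}$, and let $F'$ be a subsequential limit of $(F_n)$. Then $\partial F=T$ and $\partial F'=To$. Thus $o$ is the only face of odd degree in $F\mathbin{\triangle}F'$, and this set contains the edges of a ray $P$ starting at $o$. We give weight $1$ to the edges of $P$ in $F'$, and weight $-1$ to those in $F$. We let $W(x)$ be the total weight of $P$ between $o$ and $x$.

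Let $\Psi$ be a landscape. It certifies $Az_n$ or $A'z_n$, so the bound in Proposition~\ref{p.duality}(1) for $F_n$ is uniform in $n$, and it passes to $F'$. We call a contour of $\Psi$ \emph{regular} if it surrounds no point of $A\cup\{o,u,v\}$, and has at most one edge in $F$ and at most one in $F'$. All but finitely many contours are regular. If $P$ crosses a regular contour $\Gamma$, it does so exactly twice, once through $F$ and once through $F'$. In this case, $P\cap\Gamma^\circ$ is an interval of $P$, we have $[T,\Gamma]=1$, and $\sgn(\Gamma)=-1$ by Proposition~\ref{p.duality}(2).

We let $t(\Psi)$ be the sum over all contours of the total weight of their edges in $P$. Regular contours contribute zero. For $x$ far enough along $P$, only regular contours surround $x$. Let $n_\Psi(x)$ and $n'_\Psi(x)$ be the numbers of those that $P$ has entered through $F$ and through $F'$ respectively. Then
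\begin{equation}\label{e.nn}
W(x)=t(\Psi)+n'_\Psi(x)-n_\Psi(x),\qquad p_\Psi(x)=-n_\Psi(x)-n'_\Psi(x).
\end{equation}

\medskip\noindent\textit{Step 2.} In view of \eqref{e.nn}, we need infinitely many $x^+$ at which $n_\Psi$ vanishes for every $\Psi$ in the family, and infinitely many $x^-$ at which every $n'_\Psi$ vanishes.

Suppose that there are only finitely many $x^+$. Every face in a tail of $P$ is then surrounded by a regular contour, of some landscape in the family, that is entered through $F$. We define $V_1,V_2,\dots$ inductively: $V_n$ is the interior of such a contour around the first face of the tail that is not in $U_{n-1}=V_1\cup\dots\cup V_{n-1}$. These sets are distinct, and $P\cap U_n$ is an interval of $P$. The only edge of $F$ in $\delta V_i$ is the one through which $P$ enters $V_i$. Among these edges, only the one through which $P$ enters $U_n$ belongs to $\delta U_n$. Hence $|F\cap\delta U_n|=1$, and $|T\cap U_n|$ is odd. This contradicts Lemma~\ref{l.chain} for $\mu_\varnothing$, whose first condition holds by Proposition~\ref{p.duality}(1) because the family is finite.

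The argument for $x^-$ is the same with $F'$ in place of $F$, since $o\notin U_n$.
\end{proof}

We write $t(A):=t(\Phi_A)$. We will not need $t$ to be a measurable function of $\omega$.

\begin{lemma}[Formula for the interaction]\label{l.formula}
Almost surely, the following holds for every even $S$ and all $u\neq v$. If no closed trail that surrounds both $u$ and $v$ is $1$-stiff for $\mu_S$ or for $\mu_{Suv}$, then
\begin{equation}\label{e.formula}
s_S(u,v)=|t(Su)-t(Sv)|.
\end{equation}
\end{lemma}

\begin{proof}
Set $A:=Su$ and $A':=Sv$. By symmetry, we may assume that $\Delta:=t(A')-t(A)\ge0$. We consider the finite family of landscapes $\min(\Phi_A,\Phi_{A'}+w)$. Each of them certifies $Au=S$ or $A'u=Suv$. By the assumption, none of their contours surrounds both $u$ and $v$, and so \eqref{e.ell} gives
\begin{equation}\label{e.modular}
\ell_\Psi(S)+\ell_\Psi(Suv)=\ell_\Psi(A)+\ell_\Psi(A').
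\end{equation}
We choose $x^+$ and $x^-$ such that \eqref{e.remote} and \eqref{e.ray} hold for the whole family.

We first take $\Psi=\Phi_A$. It certifies both $S$ and $Suv$, and $\ell_\Psi(A)=h(A)$ by \eqref{e.dual} and \eqref{e.remote}. Hence \eqref{e.modular} reads $\ell_\Psi(A')=h(A')-s_S(u,v)$. It follows that
\begin{equation*}
h(A')+\phi_{A'}(x^-)=\cE(A'x^-)\ge\ell_\Psi(A'x^-)=h(A')-s_S(u,v)+\phi_A(x^-).
\end{equation*}
By \eqref{e.ray}, this means that $s_S(u,v)\ge\Delta$.

For the converse, we take $w:=\Phi_A(x^+)-\Phi_{A'}(x^+)$. By \eqref{e.ray}, we have $\Phi_A(x^-)-\Phi_{A'}(x^-)=w+2\Delta\ge w$. The corresponding landscape $\Psi$ therefore certifies both $Ax^+$ and $A'x^-$. Using \eqref{e.dual}, \eqref{e.modular}, \eqref{e.remote} and \eqref{e.ray}, we get
\begin{align*}
\cE(S)+\cE(Suv)&\ge\ell_\Psi(A)+\ell_\Psi(A')\\
&=\Phi_A(x^+)-p_\Psi(x^+)+\Phi_{A'}(x^-)-p_\Psi(x^-)\\
&=h(A)+h(A')-\Delta.
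\end{align*}
This is the inequality $s_S(u,v)\le\Delta$.
\end{proof}

\subsection{Vanishing of the interaction}

The next lemma is independent of the lattice. It says that \eqref{e.formula} has only trivial solutions with the symmetries of our problem.

\begin{lemma}[Invariant solutions are trivial]\label{l.abstract}
Let $\cE$ and $h$ be random integer-valued functions on the even and on the odd subsets of $\N$ respectively, with $\cE(\varnothing)=0$, and define $s$ by \eqref{e.s}. Assume that the law of $(\cE,h)$ is invariant under finite permutations of $\N$, and under the map
\begin{equation*}
(\cE,h)\mapsto\big(\cE(\,\cdot\,S)-\cE(S),\ h(\,\cdot\,S)-\cE(S)\big)
\end{equation*}
for every even $S$. Assume also that, almost surely, there is an integer-valued function $t$ such that \eqref{e.formula} holds for all even $S$ and all $u\neq v$. Then $s_\varnothing(1,2)=0$ almost surely.
\end{lemma}

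\begin{proof}
For an even set $S$ and $\tau\in\Z+\frac12$, we define $\eta_{S,\tau}(z):=\sgn(t(Sz)-\tau)$.

\medskip\noindent\textit{Step 1.} We show that, for every finite set $B$,
\begin{equation}\label{e.persist}
\sum_{z\in B}\eta_{S,\tau}(z)=0\quad\Longrightarrow\quad\eta_{SB,\tau}=\eta_{S,\tau}\ \text{ outside }B.
\end{equation}
Let $u,v,z$ be distinct. Adding \eqref{e.formula} for $S$ and for $Suz$, we obtain
\begin{multline*}
|t(Su)-t(Sv)|+|t(Sz)-t(Suvz)|=h(Su)+h(Sv)+h(Sz)+h(Suvz)\\
-\cE(S)-\cE(Suv)-\cE(Suz)-\cE(Svz).
\end{multline*}
The right side is symmetric in $u,v,z$. The three ways of pairing the four values of $t$ thus give the same sum of distances, which forces the two middle values to coincide. In particular, $\tau$ cannot have two of these values on each side. If $\tau$ separates $t(Su)$ from $t(Sv)$, it therefore does not separate $t(Sz)$ from $t(Suvz)$. This is \eqref{e.persist} for $B=\{u,v\}$, and the general case follows by induction.

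\medskip\noindent\textit{Step 2.} Let $\eta=\eta_{S,\tau}$ and $\eta'=\eta_{S',\tau'}$. We show that at least one of the four level sets of $(\eta,\eta')$ is finite. Otherwise, with $B:=SS'$, we can find a finite set $B'$ disjoint from $B$ such that
\begin{equation*}
\sum_{z\in B'}\eta'(z)=0\qquad\text{and}\qquad\sum_{z\in B\cup B'}\eta(z)=0,
\end{equation*}
because $\sum_B\eta$ is even. Set $S'':=S'B'$. By \eqref{e.persist}, we have $\eta=\eta_{S'',\tau}$ and $\eta'=\eta_{S'',\tau'}$ outside $B\cup B'$. One of these two functions dominates the other, which is a contradiction.

\medskip\noindent\textit{Step 3.} Fix two even sets $S$ and $S'$. We call $u$ and $v$ equivalent if $t(Su)=t(Sv)$ and $t(S'u)=t(S'v)$; this relation is determined by $s$. We show that, almost surely, every $u\notin S\cup S'$ has an infinite class. Fix $u_0\neq u$ and $M<\infty$. The points $v$ such that $s_S(u_0,v)\le M$ and $s_{S'}(u_0,v)\le M$ meet finitely many classes. Hence only finitely many $v$ satisfy these bounds and have a finite class. By invariance under the permutations that fix $S\cup S'\cup\{u_0\}$ pointwise, the probability that $u$ is one of them is zero. We conclude by letting $M$ tend to infinity.

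\medskip\noindent\textit{Step 4.} For distinct $u,v,z,z'$, we define
\begin{equation*}
\Xi_S:=\cE(Suz)-\cE(Suz')-\cE(Svz)+\cE(Svz').
\end{equation*}
By \eqref{e.s} and \eqref{e.formula},
\begin{align*}
\Xi_S&=s_S(u,z')+s_S(v,z)-s_S(u,z)-s_S(v,z')\\
&=\frac12\sum_\tau\big(\eta_{S,\tau}(u)-\eta_{S,\tau}(v)\big)\big(\eta_{S,\tau}(z)-\eta_{S,\tau}(z')\big).
\end{align*}
If $\Xi_S>0>\Xi_{S'}$, then for suitable $\tau$ and $\tau'$, the four points belong to four different level sets of $(\eta_{S,\tau},\eta_{S',\tau'})$. By Steps 2 and 3, this has probability zero when the four points lie outside $S\cup S'$.

Let $n$ be odd, and let $z,z',u_1,v_1,\dots,u_n,v_n$ be distinct. For $\xi\in\{-1,1\}^n$, let $A_\xi$ consist of the $u_i$ with $\xi_i=1$ and the $v_i$ with $\xi_i=-1$, and set
\begin{equation*}
f(\xi):=\cE(A_\xi z)-\cE(A_\xi z').
\end{equation*}
The difference $\nabla_if$ between the values of $f$ at $\xi_i=1$ and $\xi_i=-1$ is of the form $\Xi_S$, for the points $u_i,v_i,z,z'$. Almost surely, $f$ is therefore nondecreasing or nonincreasing in each coordinate, and so is its truncation $f_M$ to $[-M,M]$. The usual bound on the influences of a monotone function gives
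\begin{equation*}
2^{-n}\sum_\xi\sum_{i=1}^n|\nabla_if_M(\xi)|=2\sum_{i=1}^n\Big|2^{-n}\sum_\xi\xi_if_M(\xi)\Big|\le2M\sqrt n,
\end{equation*}
by the Cauchy--Schwarz and Bessel inequalities. By the invariance assumptions, each $f(\xi)$ has the law of $\cE(\{1,2\})$, and each $\nabla_if(\xi)$ has the law of $\Xi_\varnothing$. Since these variables are integers, we obtain for every integer $M$ that
\begin{equation*}
\P[\Xi_\varnothing\neq0]\le2\,\P\big[|\cE(\{1,2\})|>M\big]+\frac{2M}{\sqrt n}.
\end{equation*}
Letting $n$ and then $M$ tend to infinity, we see that $\Xi_\varnothing=0$ almost surely, for all distinct $u,v,z,z'$. By Step 3, we can choose $z$ and $z'$ with $t(z)=t(u)$ and $t(z')=t(v)$. Then $\Xi_\varnothing=2s_\varnothing(u,v)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.mean}]
Let $u_1,u_2,\dots$ be independent uniform faces in an $n\times n$ box, independent of $\omega$. We transfer $\cE$ and $h$ to the finite subsets $I$ of $\N$, by evaluating them at the symmetric difference of the $u_i$, $i\in I$. The invariance assumptions of Lemma~\ref{l.abstract} hold for each $n$. The law of $\cE(Az)-h(A)=\phi_A(z)$ depends neither on $A$ nor on $z$, so each transferred variable is tight as $n$ tends to infinity.

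Fix $k$. By Lemma~\ref{l.stiff}, and since all $\mu_S$ have the same translation-invariant law, the assumption of Lemma~\ref{l.formula} holds for all even subsets and all pairs of $\{u_1,\dots,u_k\}$ with probability tending to $1$. The existence of a solution $t$ to \eqref{e.formula} on the subsets of $\{1,\dots,k\}$ is a condition on finitely many integer variables. It therefore holds almost surely in every subsequential limit. These solutions have increments bounded in terms of $s$, so a diagonal argument gives a solution on all odd subsets of $\N$. Lemma~\ref{l.abstract} now yields
\begin{equation}\label{e.s.zero}
\lim_{n\to\infty}\P\big[s_\varnothing(u_1,u_2)\neq0\big]=0.
\end{equation}

By \eqref{e.s}, we have $s_\varnothing(u,v)=-\phi_u(u)-\phi_v(u)$. The common law of the variables $\phi_A(z)$ is thus symmetric. It is integrable by Lemma~\ref{l.flat}, so its mean is zero.

The difference of two height functions has constant parity. By \eqref{e.s.zero}, $\phi_{u_1}$ and $\phi_{u_2}$ have the same parity with probability tending to $1$. The same holds with $u_1$ shifted by a unit vector, since this changes its law by $O(1/n)$ in total variation. By translation invariance, $\phi_a$ and $\phi_b$ have almost surely the same parity whenever $a$ and $b$ are adjacent. By flip invariance, so do $\phi_A$ and $\phi_{Aab}$ for every odd $A$. Any two odd sets are connected by finitely many such steps.
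\end{proof}

\section{Uniqueness of the landscape with a given parity}\label{s.uniqueness}

In this section, we write $R:=To$ and $\phi:=\phi_o$. Recall that $R$ has the same law as $T$, that the law of $(R,\phi)$ is translation invariant, and that $\sgn(\Gamma)=(-1)^{[R,\Gamma]}$ for every contour of $\phi$. We let $\phi'$ be a conditionally independent copy of $\phi$ given $R$.

\begin{proposition}[The parity determines the landscape]\label{p.unique}
Almost surely, $|\phi-\phi'|\le1$ everywhere. Consequently, each $\phi_A$ is almost surely equal to a function of $(J,\pi)$.
\end{proposition}

Let $\kappa(T):=\E[\mu_\varnothing\,|\,T]$. The map $\kappa$ commutes with translations, and $\kappa(T)$ is a summable ensemble of $T$-joins by Jensen's inequality. Hence $\kappa(R)$ is a summable ensemble of $R$-joins. The next lemma is where we use that $\phi$ has mean zero.

\begin{lemma}[Joins compatible with both landscapes]\label{l.compatible}
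Almost surely, every contour of $\phi$ or $\phi'$ is $1$-stiff for $\kappa(R)$. Moreover, for every face $y$, there is an $Ry$-join $F_y$ that has at most one edge in each of these contours.
\end{lemma}

\begin{proof}
Let $\rho$ be the expected number of edges per face in a sample from $\kappa(T)$. Suppose that $F$ has the law of such a sample, and that the law of $(\phi,F)$ is translation invariant. We let each edge of $F$ spread a unit mass uniformly over the faces surrounded by its contour. The expected mass received by a face equals the expected mass sent per face, so
\begin{equation}\label{e.transport}
\rho=\E\sum_{\Gamma:\ o\in\Gamma^\circ}\frac{|F\cap\Gamma|}{|\Gamma^\circ|}.
\end{equation}

By Proposition~\ref{p.duality}(1), a sample $F$ from $\mu_\varnothing$ satisfies $|F\cap\Gamma|=[R,\Gamma]$ for every contour of $\phi$ that does not surround $o$. We translate $(R,\phi,F)$ by a uniform vector in a large box and pass to a subsequential limit. The limit is translation invariant, the laws of $(R,\phi)$ and of $F$ are unchanged, and the identity $|F\cap\Gamma|=[R,\Gamma]$ now holds for every contour. By \eqref{e.transport},
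\begin{equation}\label{e.rho}
\rho=\E\sum_{\Gamma:\ o\in\Gamma^\circ}\frac{[R,\Gamma]}{|\Gamma^\circ|}.
\end{equation}

Next, let $B$ contain each face independently with probability $\alpha\in[0,1/2]$, independently of $(R,\phi,\phi')$. Given all these variables, we sample $F$ from $\kappa(RB)$. Since $RB$ has the law of $T$, we may apply \eqref{e.transport}. We have $|F\cap\Gamma|=[RB,\Gamma]+2\half{F\cap\Gamma}$. Subtracting \eqref{e.rho} and averaging over $B$, we get
\begin{equation*}
2\,\E\sum_{\Gamma:\ o\in\Gamma^\circ}\frac{\half{F\cap\Gamma}}{|\Gamma^\circ|}=-\E\sum_{\Gamma:\ o\in\Gamma^\circ}\sgn(\Gamma)\,\frac{1-(1-2\alpha)^{|\Gamma^\circ|}}{2|\Gamma^\circ|}.
\end{equation*}
The same identity holds for $\phi'$. For $\alpha=0$, it gives the first assertion.

The fraction on the right is at most $\alpha$. By Lemma~\ref{l.flat} and dominated convergence, the right side is $-\alpha\E[\phi(o)]+o(\alpha)$ as $\alpha$ tends to $0$. This is $o(\alpha)$ by Proposition~\ref{p.mean}. For each fixed closed trail, the probability that it is a contour of $\phi$ or $\phi'$ and contains two edges of $F$ is thus $o(\alpha)$. We now condition on the event $\{y\in B\}$, which has probability $\alpha$ and is independent of $(R,\phi,\phi')$, and we let $\alpha$ tend to $0$. In any subsequential limit in law of $(R,\phi,\phi',F)$, the last coordinate has the properties required of $F_y$.
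\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.unique}]
\textit{Step 1.} We call a finite set of faces $U$ \emph{tight} if $|R\cap U|$ is odd and $|F_y\cap\delta U|\le1$ for every $y$. By \eqref{e.parity}, $F_y$ then avoids $\delta U$ whenever $y\in U$. We show that the union of two intersecting tight sets $U$ and $V$ is tight.

For $y\in U\cap V$, the join $F_y$ avoids $\delta(U\cup V)$, so $|R\cap(U\cup V)|$ is odd. For $y\in U\cup V$, the join $F_y$ avoids $\delta U$ or $\delta V$, so it has at most one edge in $\delta(U\cup V)$. For $y\notin U\cup V$, the number of such edges is odd and at most $2$. This proves the claim.

\medskip\noindent\textit{Step 2.} Fix a face $z$, and let $F$ be in the support of $\kappa(R)$. As in Lemma~\ref{l.ray}, the set $F\mathbin{\triangle}F_z$ contains a ray $P$ starting at $z$. We give weight $1$ to its edges in $F_z$ and weight $-1$ to its edges in $F$, and we let $W(x)$ be the total weight up to $x$.

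Let $\Gamma$ be a contour of $\phi$ or $\phi'$. If it surrounds $z$, it contains exactly one edge of $F\cup F_z$. The ray crosses this edge, whose weight is $\sgn(\Gamma)$. If $\Gamma$ does not surround $z$ but is crossed by $P$, then it is crossed once through $F$ and once through $F_z$, and $\Gamma^\circ$ is tight. For $x$ far enough along $P$, we thus have
\begin{equation}\label{e.two}
W(x)=\phi(z)+m(x)=\phi'(z)+m'(x),
\end{equation}
where $m(x)$ is the total weight of the edges through which $P$ has entered the contours of $\phi$ that surround $x$, and $m'(x)$ is defined likewise for $\phi'$.

Suppose that any two consecutive faces in some tail of $P$ are surrounded by a common contour of $\phi$ or $\phi'$. After shortening the tail, the interiors of these contours form a sequence of tight sets, each of which meets the next. By Step 1, all their partial unions are tight. This contradicts Lemma~\ref{l.chain} for $\kappa(R)$, with $j=0$.

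There are therefore faces $x$ arbitrarily far along $P$ such that every contour surrounding $x$ contains the edge $e$ through which $P$ leaves $x$. Each of $\phi$ and $\phi'$ has at most one such contour, and $P$ has entered it through an edge whose weight is opposite to that of $e$. Hence $|m(x)-m'(x)|\le1$, and $|\phi(z)-\phi'(z)|\le1$ by \eqref{e.two}.

\medskip\noindent\textit{Step 3.} If $\phi(o)$ and $\phi'(o)$ have the same parity, then $\phi-\phi'$ is even everywhere, so $\phi=\phi'$. The conditional law of $\phi$ given $(R,\pi)$ is thus a point mass. The same holds for $\phi_A$ given $(TA,\pi)$, since $(TA,\phi_A)$ has the law of $(R,\phi)$ and $\pi=(-1)^{\phi_A(o)}$.
\end{proof}

\section{Absence of coexistence}\label{s.AW}

In this last section, we reach a contradiction with \eqref{e.hyp}. By Proposition~\ref{p.mean}, the sign $\pi$ is invariant under the flips \eqref{e.flip}. The conditional law of $J$ given $\pi$ is therefore invariant under the reversal of any coupling, which means that $\pi$ is independent of $J$. A unit translation changes $\pi$ into $(-1)^{\phi_A(o')}=-\pi$, where $o'$ is adjacent to $o$. Hence $\pi$ is a fair sign, and it is invariant under translations by $2\Z^2$.

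If the edge $e$ separates the faces $a$ and $b$, then $\cE(\partial e)=\phi_a(b)-\phi_a(a)$. By Proposition~\ref{p.unique}, this is a function of $(J,\pi)$. Flipping one edge at a time, we can write $\cE(\partial K)=g^\pi_K(J)$ for every finite set of edges $K$. The functions $g^+$ and $g^-$ are both defined for almost every $J$, and they are covariant under translations by $2\Z^2$. The next lemma is a version of the argument of \cite{AW}.

\begin{lemma}[Equality of the excitation energies]\label{l.AW}
We have $g^+=g^-$ almost everywhere.
\end{lemma}

\begin{proof}
We set $Q_K:=g_K^+-g_K^-$. By \eqref{e.flip},
\begin{equation}\label{e.cocycle}
Q_{KK'}(J)=Q_K(J)+Q_{K'}(J^K).
\end{equation}
Suppose that $K$ is contained in a box of side $n$. Deleting the edges that leave the box changes each finite-volume ground-state energy by $O(n)$. Up to an error of this order, $\cE(\partial K)$ is thus the change in the least number of unsatisfied edges of the isolated box, which depends only on $J$. For an absolute constant $C$, we therefore have
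\begin{equation}\label{e.boundary}
|Q_K|\le Cn.
\end{equation}

For an edge $e$, let $q_e:=J_eQ_{\{e\}}$. We have $|q_e|\le2$, and $q_e$ does not depend on $J_e$, by \eqref{e.cocycle}. It suffices to show that $q_e=0$ almost surely. Suppose that this fails for some $e$. For an edge $f$, let $q_f^{(k)}$ be the conditional expectation of $q_f$ given the couplings within distance $k$ of $f$. We fix $m$ such that $q_e^{(m)}$ is not identically zero, and we set $w_f:=q_f^{(m)}/2$ and $a:=\E[w_e^2]>0$.

Let $\cK_N$ consist of the $N^2$ translates of $e$ by the vectors of $4m\{1,\dots,N\}^2$. The variables $w_f$, for $f\in\cK_N$, do not depend on the couplings in $\cK_N$. We define
\begin{equation*}
Y(J):=Q_{K(J)}(J),\qquad\text{where }K(J):=\{f\in\cK_N:\ J_f=-1\}.
\end{equation*}
By \eqref{e.boundary}, we have $|Y|\le4CmN$. By \eqref{e.cocycle}, the difference between the values of $Y$ at $J_f=1$ and at $J_f=-1$ is $q_f$, for every $f\in\cK_N$.

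Fix $M\ge1$, and let $N\ge M$. For $0\le\eps\le M/N$, let $\E_\eps$ denote the expectation under the probability density $\prod_{f\in\cK_N}(1+\eps w_fJ_f)$. The second moment of this density is at most $(1+\eps^2)^{N^2}\le e^{M^2}$, and
\begin{equation*}
\frac{\mathrm d}{\mathrm d\eps}\E_\eps[Y]=\frac12\sum_{f\in\cK_N}\E_\eps[w_fq_f].
\end{equation*}
Let $k\ge m$. By the Cauchy--Schwarz inequality, replacing $q_f$ by $q_f^{(k)}$ changes each term by at most $e^{M^2/2}\|q_e-q_e^{(k)}\|_{L^2}$. The product $w_fq_f^{(k)}$ involves a number of couplings in $\cK_N$ that is bounded in terms of $k$, so $\E_\eps[w_fq_f^{(k)}]=2a+O_k(\eps)$. We integrate in $\eps$, and let $N$ and then $k$ tend to infinity. This gives
\begin{equation*}
\lim_{N\to\infty}\frac{\E_{M/N}[Y]-\E[Y]}{N}=aM.
\end{equation*}
The left side is at most $8Cm$, which is impossible for large $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
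Every even set is of the form $\partial K$ with $K$ finite. By Lemma~\ref{l.AW}, the whole family $\cE$ is therefore a function of $J$. So are $\Phi_o$, its contours, and $\pi$. But $\pi$ is a fair sign independent of $J$. This contradiction shows that \eqref{e.hyp} cannot hold.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AN} M.~Aizenman and B.~Nachtergaele. Geometric aspects of quantum spin states. {\em Comm. Math. Phys.}, 164:17--63, 1994.

\bibitem{AW} M.~Aizenman and J.~Wehr. Rounding effects of quenched randomness on first-order phase transitions. {\em Comm. Math. Phys.}, 130:489--528, 1990.

\bibitem{ADNS} L.-P. Arguin, M.~Damron, C.~M. Newman, and D.~L. Stein. Uniqueness of ground states for short-range spin glasses in the half-plane. {\em Comm. Math. Phys.}, 300:641--657, 2010.

\bibitem{ARS} J.~E. Avron, G.~Roepstorff, and L.~S. Schulman. Ground state degeneracy and ferromagnetism in a spin glass. {\em J. Stat. Phys.}, 26:25--36, 1981.

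\bibitem{BMRU82} F.~Barahona, R.~Maynard, R.~Rammal, and J.-P. Uhry. Morphology of ground states of two-dimensional frustration model. {\em J. Phys. A}, 15:673, 1982.

\bibitem{BMRU80} I.~Bieche, R.~Maynard, R.~Rammal, and J.-P. Uhry. On the ground states of the frustration model of a spin glass by a matching method of graph theory. {\em J. Phys. A}, 13:2553, 1980.

\bibitem{CPST} N.~Chandgotia, R.~Peled, S.~Sheffield, and M.~Tassy. Delocalization of uniform graph homomorphisms from $\Z^2$ to $\Z$. {\em Comm. Math. Phys.}, 387:621--647, 2021.

\bibitem{Chatterjee} S.~Chatterjee. Spin glass phase at zero temperature in the Edwards--Anderson model. {\em Preprint, arXiv:2301.04112}, 2023.

\bibitem{EJ} J.~Edmonds and E.~L. Johnson. Matching, Euler tours and the Chinese postman. {\em Math. Programming}, 5:88--124, 1973.

\bibitem{EA} S.~F. Edwards and P.~W. Anderson. Theory of spin glasses. {\em J. Phys. F}, 5:965, 1975.

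\bibitem{Forgacs} G.~Forgacs. Ground-state correlations and universality in two-dimensional fully frustrated systems. {\em Phys. Rev. B}, 22:4473, 1980.

\bibitem{Hartmann} A.~K. Hartmann. Droplets in the two-dimensional $\pm J$ Ising spin glass. {\em Phys. Rev. B}, 77:144418, 2008.

\bibitem{JLMM} T.~J\"org, J.~Lukic, E.~Marinari, and O.~C. Martin. Strong universality and algebraic scaling in two-dimensional Ising spin glasses. {\em Phys. Rev. Lett.}, 96:237205, 2006.

\bibitem{KL} H.~G. Katzgraber and L.~W. Lee. Correlation length of the two-dimensional Ising spin glass with bimodal interactions. {\em Phys. Rev. B}, 71:134404, 2005.

\bibitem{KNS} I.~Kimchi, A.~Nahum, and T.~Senthil. Valence bonds in random quantum magnets: theory and application to YbMgGaO$_4$. {\em Phys. Rev. X}, 8:031028, 2018.

\bibitem{Kita} N.~Kita. Tight cuts in bipartite grafts I: capital distance components. {\em Preprint, arXiv:2202.00192}, 2022.

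\bibitem{LSM} E.~Lieb, T.~Schultz, and D.~Mattis. Two soluble models of an antiferromagnetic chain. {\em Ann. Physics}, 16:407--466, 1961.

\bibitem{LP} L.~Lov\'asz and M.~D. Plummer. {\em Matching theory}. North-Holland, Amsterdam, 1986.

\bibitem{MB} I.~Morgenstern and K.~Binder. Magnetic correlations in two-dimensional spin-glasses. {\em Phys. Rev. B}, 22:288, 1980.

\bibitem{NS01} C.~M. Newman and D.~L. Stein. Are there incongruent ground states in 2D Edwards--Anderson spin glasses? {\em Comm. Math. Phys.}, 224:205--218, 2001.

\bibitem{NS26} C.~M. Newman and D.~L. Stein. Absence of $\sigma$-criticality in short-range spin glasses. {\em Preprint, arXiv:2611.31584}, 2026.

\bibitem{PB} J.~Poulter and J.~A. Blackman. Exact algorithm for spin correlation functions of the two-dimensional $\pm J$ Ising spin glass in the ground state. {\em Phys. Rev. B}, 72:104422, 2005.

\bibitem{Sebo} A.~Seb\H{o}. Undirected distances and the postman-structure of graphs. {\em J. Combin. Theory Ser. B}, 49:10--39, 1990.

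\bibitem{Seymour} P.~D. Seymour. On odd cuts and plane multicommodity flows. {\em Proc. London Math. Soc. (3)}, 42:178--192, 1981.

\bibitem{THM} C.~K. Thomas, D.~A. Huse, and A.~A. Middleton. Zero- and low-temperature behavior of the two-dimensional $\pm J$ Ising spin glass. {\em Phys. Rev. Lett.}, 107:047203, 2011.

\bibitem{WZ} W.~F. Wolff and J.~Zittartz. Correlations in inhomogeneous Ising models. I. {\em Z. Phys. B}, 47:341, 1982.

\end{thebibliography}

\end{document}
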